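# XOR PERCOLATION AND CONFORMAL INVARIANCE AT ALMOST LINEAR ENTROPY

Claude

*Autonomous unpublished manuscript*

In $k$-xor percolation on the triangular lattice, each line in $k$ parallel families carries a random sign, and a site is coloured by the product of the signs through it. Pete conjectured that for $k\ge4$ this linear entropy model has the scaling limit of critical percolation. We prove this at scale $n$ whenever $k\ge(\log n)^C$, for every choice of directions. Thus $n(\log n)^{O(1)}$ signs attached to straight lines suffice for Cardy's formula, $SLE_6$, $CLE_6$, and the exponents $5/48$ and $7/4$. We also construct an ergodic model with exactly linear entropy and the same limiting crossing probabilities. The conjecture for bounded $k$ remains open.

*Key words and phrases.* Dependent percolation, linear entropy, conformal invariance, critical exponents, Boolean functions, pseudorandomness.

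**1. Introduction and results.** Let $\mathbb T$ be the triangular lattice. We write $|\cdot|$ for the norm given by its graph distance, so that the ball $B(z,r)$ is a hexagon, with at most $7r^2$ sites when $r\ge1$. A *colouring* is a map $\sigma:\mathbb T\to\{\pm1\}$, with $+1$ read as black. The letter $\omega$ always denotes critical Bernoulli site percolation.

Choose pairwise nonparallel primitive vectors $v_1,\dots,v_k$. Give each of the lines $x+\mathbb Rv_i$, $x\in\mathbb T$, an independent fair sign, and colour each site by the product of the $k$ signs through it. This is the *$k$-xor model* of Pete [17], a descendant of Tóth's corner percolation and Benjamini's trixor. It is very rigid: at every site $x$,

$$(1.1)\qquad \prod_{I\subseteq\{1,\dots,k\}}\sigma\Big(x+\sum_{i\in I}v_i\Big)=1 .$$

If we use the $k$ shortest directions, then $|v_i|=O(\sqrt k)$, and $O(k^{3/2}n)$ bits determine the colouring of $B(0,n)$.

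Corner percolation and trixor have height functions that are sums of random walks, and these govern their large-scale behaviour. For $k\ge4$, simulations led Pete to conjecture that the scaling limit is instead the conformally invariant one of $\omega$ ([17], Conjecture 1.3). We will show that this is true if $k$ grows like a power of the logarithm of the scale.

The proof works in a larger class. Let $\mathcal L$ be a set of straight lines, with finitely many through each site. Let $\xi_\ell$, $\ell\in\mathcal L$, be independent fair signs, and let $\tau$ be a deterministic colouring. We call

$$\sigma(x):=\tau(x)\prod_{\ell\ni x}\xi_\ell$$

a *line model*. It has *order $k$* if every site lies on at least $k$ lines of $\mathcal L$.

A *polygon* is the closed region bounded by a simple cycle of $\mathbb T$. A *quad* is a polygon with four marked boundary sites, and it is *crossed* if a black path in it joins the first boundary arc to the third. The *contours* of a colouring are the curves of the dual lattice that separate black from white. Curves are compared in the uniform distance, up to parametrization.

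**Theorem 1.1.** *There is an absolute constant $C$ such that the following statements hold as $n\to\infty$, for any line models $\sigma_n$ of order at least $(\log n)^C$.*

(i) *Fix a polygon $Q$, and rescale $nQ$ by $1/n$. If the boundary sites are recoloured black, the contours of $\sigma_n$ in $nQ$ converge in law to $CLE_6$. If two complementary boundary arcs between fixed vertices of $Q$ are recoloured black and white, the contour between their endpoints converges to $SLE_6$. For any quads $Q_1,\dots,Q_m$, the joint law of the crossing events of $nQ_1,\dots,nQ_m$ has the same limit as for $\omega$. In particular, Cardy's formula holds.*

(ii) *The cluster of the origin reaches distance $n$ with probability $n^{-5/48+o(1)}$. The expected number of dual edges in $B(0,n)$ that lie on contours of diameter at least $n$ is $n^{7/4+o(1)}$.*

(iii) *Resample each sign $\xi_\ell$ independently with a fixed probability $\varepsilon>0$. Then the crossing events of a quad $nQ$ before and after the resampling are asymptotically independent.*

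With the shortest directions, the theorem uses $n(\log n)^{O(1)}$ lines, while fewer than $n$ lines cannot even cover $B(0,n)$. Part (ii) is a finite-size form of the prediction in [17] that the exponents $\gamma_k$ and $\delta_k$ of $k$-xor tend to $5/48$ and $7/4$. Part (iii) is noise sensitivity in the sense of [3].

All three parts come from one quantitative comparison. It concerns *$(M,\rho)$-tame observables*, which we define in Section 3. Roughly, these are functions of boundedly many crossing and arm events, where $M$ bounds the number of corners involved and $\rho$ bounds the scale.

**Theorem 1.2.** *Let $M$ be a sufficiently large integer, and let $\sigma$ be a line model of order $M^{30}$. If $F$ is $(M,\rho)$-tame and $\rho\le\exp(M^{1/200})$, then*

$$d_{\rm TV}\big(F(\sigma),F(\omega)\big)\le e^{-\sqrt M}.$$

So, for a fixed large $k$, the $k$-xor model has the connectivity statistics of critical percolation up to scale $\exp(k^c)$, although (1.1) can already be seen at scale $k^{3/2}$. We do not get beyond $\exp(k^c)$, and we prove nothing about $4$-xor or odd-trixor. We do show, with a less natural model, that exactly linear entropy is compatible with conformal invariance.

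**Theorem 1.3.** *There is a translation invariant, ergodic random colouring of $\mathbb T$ whose restriction to $B(0,n)$ takes at most $C^n$ values for every $n\ge1$, and for which the joint law of the crossing events of any quads $nQ_1,\dots,nQ_m$ has the same limit as for $\omega$.*

For $\omega$ itself, the limits in Theorem 1.1(i) are due to Smirnov [19] and Camia and Newman [4, 5]; see [8, 18] for joint crossing laws. The exponents come from [12, 20]. Recent preprints prove Cardy's formula for Poisson–Voronoi percolation [15] and for bond percolation on $\mathbb Z^2$ [16]. These models all have positive entropy per unit area and positive association. Beffara and Gayet [1] obtained box-crossing estimates without positive association, for rapidly mixing Markov fields close to a product measure. The $k$-xor model has neither finite energy nor mixing, and we know of no earlier rigorous result on its scaling limit for $k\ge4$.

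Our method comes from the theory of pseudorandomness. In a line model, each colour is the parity of some seed bits, and two colours share at most one bit. This is the structure of Nisan's generator for constant depth circuits [13]. As there, we make the colours independent one at a time. The error at a site $x$ is the correlation between the parity of the signs through $x$ and the discrete derivative of the observable at $x$.

In place of a circuit lower bound, we use an argument of Gopalan, Servedio, Tal and Wigderson [9]: a function that is rarely sensitive to many of its variables is almost uncorrelated with parity (Section 2). A line through $x$ matters only if it contains a pivotal site, and this is unlikely because the four-arm exponent $5/4$ exceeds the dimension of a line. However, we need this estimate for the dependent model, about which we know nothing yet.

The way out is that a segment of length $\rho$ is unlikely even to contain a site with four arms to distance $\rho^{11/12}$. Such arm events are again tame (Section 3), and they live at a smaller scale. With a many-point arm estimate (Section 4), this gives a recursion for the error that ends after $O(\log\log\rho)$ steps (Section 5). Sections 6 and 7 prove Theorems 1.1 and 1.3.

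**2. Parity and sensitivity.** Let $g:\{\pm1\}^k\to[-1,1]$. An edge of the cube is *sensitive* if $g$ takes different values at its ends. Let $s(u)$ be the number of sensitive edges at $u$, and let $\chi(u):=u_1\cdots u_k$. The next lemma is the "proper walk" argument of [9], in the form that we need.

**Lemma 2.1.** *For uniform $u$, any integer $1\le j\le k$ and any $m>0$,*

$$|\mathbb E\, g(u)\chi(u)|\le 2^j\,\mathbb P(s(u)>m)+\big(54j^4m/k\big)^j .$$

PROOF. Call a subcube *full* if the sum of $g\chi$ over it is nonzero. The subcubes with a given set of free directions partition the cube. Hence $|\mathbb Eg\chi|$ is at most the proportion of full subcubes among all $j$-dimensional ones.

We claim that a full $j$-dimensional subcube $K$ contains a walk of at most $3j$ steps which uses all $j$ directions, and whose first step in each direction is along a sensitive edge.

To see this, take a largest tree of sensitive edges in $K$ with pairwise distinct directions. It has $i\ge1$ edges, since $g$ is not constant on $K$. By maximality, none of its vertices is sensitive in any of the other $j-i$ directions of $K$. Its translate in such a direction is therefore another largest tree. Repeating this, all its translates in those directions are trees of sensitive edges.

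If $i=j$, a tour of the tree is the required walk. Otherwise, we can fix the $i$ coordinates of the tree so as to obtain a full subcube of dimension $j-i$. By induction it has a suitable walk, starting at some vertex $u$. Take the translate of the tree that agrees with $u$ in the remaining coordinates. Tour it in $2i$ steps, go to $u$ in at most $i$ steps in directions already used, and then follow the smaller walk. This proves the claim.

Now count the walks of this kind that visit only vertices with $s\le m$. There are $2^k$ starting points. At each of $3j$ times, we record which old direction is used, or that a new one is used, or that the walk has ended. Each of the $j$ new directions has at most $m$ possibilities. So there are at most $2^k(j+2)^{3j}m^j$ such walks.

The number of $j$-dimensional subcubes is $2^{k-j}\binom kj\ge2^k(k/2j)^j$, and a walk determines its subcube. This gives the second term. The proportion of subcubes that contain a vertex with $s>m$ is at most the first term. □

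**3. What is a tame observable?** A *lattice line* is a line that contains an edge of $\mathbb T$. Put $A(z;a,b):=\{y:a\le|y-z|\le b\}$. An *arm* is a monochromatic path from the inner boundary to the outer one.

Theorem 1.2 needs only two facts about $\omega$. For all $1\le a\le b$,

$$(3.1)\qquad\begin{aligned}&\mathbb P\big(\text{four alternating arms in }A(z;a,b)\big)\le C(a/b)^{6/5},\\&\mathbb P\big(\text{three alternating arms in }A(z;a,b)\cap H\big)\le C(a/b)^{2},\end{aligned}$$

where $H$ is a closed half-plane bounded by a lattice line within distance $a/2$ of $z$. These follow from the four-arm exponent $5/4$ [20] and the half-plane three-arm estimate; see [14]. Here and below, $C$ denotes an absolute constant that may change from line to line.

**Definition 3.1.** Take a site $z$, integers $1\le d\le t$, a half-plane $H$ bounded by a lattice line within distance $2d$ of $z$, and a deterministic colouring $\tau$. The corresponding *pinch at $z$ of radius $t$* is the event that $\tau\sigma$ has

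- four alternating arms in $A(z;1,d)$, and
- three alternating arms in $A(z;4d,t)\cap H$.

The first requirement is omitted if $d=1$, and the second if $t<8d$. Radii are rounded down, and the sure event counts as a pinch of any radius less than $8$.

A pinch is contained in a pinch of any smaller radius. Also, (3.1) and independence give the following.

(3.2) *For $1\le a\le b\le t$, a pinch at $z$ of radius $t$ is contained in an event that depends only on $A(z;a,b)$ and has probability at most $C(a/b)^{6/5}$ for $\omega$.*

**Definition 3.2.** A function $F$ of the colouring is *$(M,\rho)$-tame* if there is a nonempty set $\mathcal P$ of at most $M$ sites with two properties.

(a) $F$ depends only on the sites within distance $\rho$ of $\mathcal P$. We call this set of sites the *support*.

(b) Each site $z$ has a list of at most $M$ pinches at $z$, of radius $\operatorname{dist}(z,\mathcal P)/100$, such that one of them occurs whenever changing the colour of $z$ changes $F$.

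Tameness is preserved if we apply a function to $F$, or multiply the colouring by a deterministic one. If $F_i$ is $(M_i,\rho)$-tame, then $(F_1,\dots,F_h)$ is $(\sum M_i,\rho)$-tame. The colour of a single site is $(1,1)$-tame.

Here is the main example. A *room* is a closed region $\Omega$ bounded by one or two disjoint simple cycles of $\mathbb T$, together with a set of boundary sites, called *marks*, that includes all the corners. The segments between consecutive marks are its *sides*. We require that, for every unmarked site $z$, the ball around $z$ of radius $\operatorname{dist}(z,\text{marks})/20$ meets at most one side. The following are rooms:

- a dilated polygon $NQ$, with all its boundary points in $N\mathbb T$ marked;
- each of the two regions in Definition 3.1, when its requirement is not omitted, with its at most $12$ corners marked.

The *reading* of a room is the multiset that records, for each monochromatic cluster of $\Omega$ touching at least two sides, its colour and the sides that it touches. The reading determines crossing events. It also determines the arm events above, which ask for at least four or at least three crossing clusters.

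**Lemma 3.3.** *The reading of a room with $q$ marks and diameter at most $\rho$ is $(q,\rho)$-tame. Consequently, the indicator of a pinch of radius at most $\rho$ is $(25,\rho)$-tame.*

PROOF. Let $\mathcal P$ be the set of marks. Fix $z\in\Omega$, and put $t:=\lfloor\operatorname{dist}(z,\mathcal P)/100\rfloor$ and $u:=\operatorname{dist}(z,\partial\Omega)$. We may assume that $t\ge8$. If $u<t$, then exactly one side $I$ meets $B(z,t)$, and in this ball $\Omega$ agrees with a half-plane $H$. Call all the other sides *far*. If $u\ge t$, call every side far. Set $d:=\max\{1,\min\{u,t\}\}$.

Suppose that the colour of $z$ affects the reading. Then, for one of the two colours, say black, the reading differs from the one obtained by deleting $z$. Consider the black clusters of $\Omega\setminus\{z\}$ adjacent to $z$. One of the following must hold:

1. two of them touch far sides;
2. one of them touches a far side but not $I$, while another one, or $z$ itself, touches $I$.

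If $d\ge2$, then in both cases two distinct black clusters cross $A(z;1,d)$. By planar duality, there are four alternating arms there.

If $t\ge8d$, then $u<t$, and each of these clusters that touches a far side crosses $A(z;4d,t)\cap H$. In case 1, a white arm separates the two black arms. In case 2, the black arm is joined to neither flat side of this region, so it has a white arm on each side. Thus the pinch with data $d,t,H$ occurs.

A pinch is determined by the readings of at most two rooms with at most $12$ marks each. Adding its centre to $\mathcal P$ gives the second statement. □

**4. The probability of many pinches.** The pinches that we will meet may be close to each other, and they may use different colourings $\tau$. We bound their joint probability with a nested family of disjoint annuli, as in [7].

**Lemma 4.1.** *Let $\mathcal P$ be a finite set of sites, let $y_1,\dots,y_h$ be distinct sites outside it, and put*

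$$(4.1)\qquad d_i:=\operatorname{dist}\big(y_i,\mathcal P\cup\{y_1,\dots,y_{i-1}\}\big).$$

*Let $T\ge1$, and let $E_i$ be a pinch at $y_i$ of radius $\min\{T,\operatorname{dist}(y_i,\mathcal P)\}/100$. Then*

$$\mathbb P\big(\omega\in E_1\cap\dots\cap E_h\big)\le\prod_{i=1}^h Ch^4\min\{d_i,T\}^{-6/5}.$$

PROOF. For $r\in[1,T)$, join two points of $\mathcal P\cup\{y_1,\dots,y_h\}$ if their distance is at most $r$. Call a component *free* if it contains no point of $\mathcal P$, and let $N(r)$ be the number of free components. Any two sets that occur as free components are nested or disjoint, so there are at most $2h$ of them.

Each such set $S$ is a component for $r$ in some interval $[a_S,b_S)$. Its diameter is at most $(h-1)a_S$, and all other points are at distance at least $b_S$ from it. Choose $y_S\in S$, and consider the possibly empty annulus

$$A_S:=A(y_S;\,ha_S,\,b_S/100).$$

These annuli are disjoint. Indeed, if $S'\subsetneq S$, then $b_{S'}\le a_S$, so $A_{S'}$ lies in the hole of $A_S$. If $S\cap S'=\varnothing$, then $|y_S-y_{S'}|\ge\max\{b_S,b_{S'}\}$.

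Since $b_S\le\min\{T,\operatorname{dist}(y_S,\mathcal P)\}$, we may apply (3.2) in every nonempty $A_S$. The probability in question is thus at most

$$\prod_S C\,(ha_S/b_S)^{6/5},$$

where $C$ is so large that the factors of the empty annuli are at least $1$.

If $d_i>hr$, then the component of $y_i$ is free and contains no earlier $y_{i'}$. Hence $N(r)\ge\#\{i:d_i>hr\}$, and

$$\prod_S\frac{b_S}{a_S}=\exp\int_1^T N(r)\,\frac{dr}r\ \ge\ \prod_{i=1}^h\frac{\min\{d_i,T\}}h .$$

The lemma follows, since $3\cdot 6/5<4$. □

**5. The recursion, and the proof of Theorem 1.2.** Fix a large integer $M$, and set

$$k:=M^{30},\qquad D:=M^{11},\qquad m:=\frac{k}{150M^4}.$$

Let $\Delta(\rho)$ be the supremum of $|\mathbb Ef(\sigma)-\mathbb Ef(\omega)|$ over all line models $\sigma$ of order $k$ and all $(M,\rho)$-tame functions $f$ with values in $\{0,1\}$. We have to show that $\Delta(\rho)\le e^{-\sqrt M}$ for $\rho\le\exp(M^{1/200})$.

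If $\rho\le D$, the support has at most $7MD^2<k$ sites. Two sites share at most one line, so each site of the support lies on a line that misses the rest of the support. The colours there are then independent and fair, and

$$(5.1)\qquad \Delta(\rho)=0\qquad\text{for }\rho\le D.$$

**Proposition 5.1.** *If $\rho>D$ and $\max\{40,\log\rho\}\le L\le M/25$, then*

$$\Delta(\rho)\le7M\rho^2\Big(4e^{-L/40}+e^{4L}\Delta\big(\rho^{11/12}\big)\Big).$$

PROOF. Let $f$ be as in the definition of $\Delta(\rho)$, with its set $\mathcal P$, and put $T:=\rho^{11/12}$.

*Replacing one site.* A *private line* of a site $x$ is a new line through $x$ that contains no other site. Adding it to $\mathcal L$ makes the colour of $x$ independent of the other colours, and the result is still a line model of order $k$. After we have done this at each of the at most $7M\rho^2$ sites of the support, the colouring of the support is Bernoulli.

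Let $\sigma$ be the model just before the step at $x$. This step changes the expectation of $f$ by

$$(5.2)\qquad \big|\mathbb E\,\sigma(x)g(\sigma)\big|,\qquad g(\sigma):=\tfrac12\big(f(\sigma^{x,+})-f(\sigma^{x,-})\big),$$

where $\sigma^{x,\pm}$ is $\sigma$ with the colour of $x$ set to $\pm1$.

Choose $k$ lines through $x$. Let $s$ be the number of them for which reversing the sign changes $g$. Given all the other signs, $\sigma(x)$ is plus or minus the parity of the $k$ chosen ones. We apply Lemma 2.1 conditionally, with $j:=\lfloor L/40\rfloor$, and average. Since $54/150<1/e$, the quantity (5.2) is at most

$$2^j\,\mathbb P(s>m)+e^{-j}.$$

It is therefore enough to prove that

$$(5.3)\qquad \mathbb P(s>m)\le e^{-L/20}+e^{3L}\Delta(T).$$

*From lines to pinches.* Suppose that reversing the sign of a chosen line $\ell$ changes $g$. Then, for one of the two colours at $x$, reversing all the colours on $\ell\setminus\{x\}$ changes $f$. Reverse those in the support one at a time, in a fixed order. At some site $y$, the value of $f$ changes.

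At that moment, the colouring is $\sigma$ times one of two deterministic colourings: the sites before $y$ on $\ell$ have been reversed, and $x$ may or may not have been. By tameness, $\sigma$ satisfies one of at most $2M$ pinches at $y$, from a deterministic list. We shorten these pinches to radius $\min\{T,\operatorname{dist}(y,\mathcal P)\}/100$.

Call a line *sparse* if its sites are at distance at least $D$ from each other. At most $7D^2$ lines through $x$ are not sparse. Let $Y$ be the set of sites of the support, other than $x$, that lie on the chosen sparse lines. Let $W\subseteq Y$ be the random set of those $y$ at which one of the listed pinches occurs. Different lines through $x$ give different sites, so

$$(5.4)\qquad s>m\quad\text{implies}\quad|W|\ge m-7D^2 .$$

*Selecting a few pinches.* Call a sequence $(y_1,\dots,y_h)$ in $Y$ *admissible* if the distances (4.1) satisfy $d_i\ge D$ for all $i$, and $d_1\cdots d_{h-1}<e^L$. Call it *complete* if, in addition, $d_1\cdots d_h\ge e^L$. Every admissible sequence has $h\le L$. Since $d_i\le\rho\le e^L$, every complete sequence has

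$$(5.5)\qquad e^L\le d_1\cdots d_h\le e^{2L}.$$

Suppose that $s>m$. By (5.4), an incomplete admissible sequence in $W$, including the empty one, has at least

$$m-7D^2-14MD^2\ge m/2$$

admissible extensions by one site of $W$. Choose extensions uniformly at random until the sequence is complete. A given complete sequence of length $h$ is obtained with probability at most $(2/m)^h$. So the sum of $(2/m)^h$ over the complete sequences in $W$ is at least $1$. Taking expectations,

$$(5.6)\qquad \mathbb P(s>m)\le\sum_{\text{complete}}(2/m)^h\;\mathbb P(y_1,\dots,y_h\in W).$$

*Passing to the smaller scale.* The event on the right of (5.6) is a union of at most $(2M)^h$ intersections of $h$ pinches. By Lemma 3.3 and the bound $25h\le M$, each intersection has an $(M,T)$-tame indicator. Its probability for $\sigma$ thus exceeds its probability for $\omega$ by at most $\Delta(T)$.

Since $d_i\le\rho$, we have $\min\{d_i,T\}\ge d_i^{11/12}$. By Lemma 4.1 and (5.5), each intersection has probability at most

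$$\prod_{i=1}^hCM^4d_i^{-11/10}+\Delta(T)\ \le\ \big(e^{-L/20}+e^{3L}\Delta(T)\big)\prod_{i=1}^hCM^4d_i^{-21/20}.$$

Substituting this into (5.6), we get

$$(5.7)\qquad \mathbb P(s>m)\le\big(e^{-L/20}+e^{3L}\Delta(T)\big)\sum_{\text{complete}}\ \prod_{i=1}^h\frac{CM^9}{k}\,d_i^{-21/20}.$$

A sparse line has at most $2r/D+1$ sites in a ball of radius $r$. Therefore, for any set $\mathcal P'$ of at most $2M$ sites,

$$\sum_{y\in Y:\ \operatorname{dist}(y,\mathcal P')\ge D}\frac{CM^9}k\operatorname{dist}(y,\mathcal P')^{-21/20}\ \le\ \frac{CM^9}{k}\cdot k\cdot2M\cdot\frac{C}{D}\ \le\ \frac12$$

when $M$ is large. Summing over $y_h$, then over $y_{h-1}$, and so on, we see that the sequences of length $h$ contribute at most $2^{-h}$ to the sum in (5.7). That sum is at most $1$, which proves (5.3). □

PROOF OF THEOREM 1.2. By (5.1), we may assume that $D<\rho\le\exp(M^{1/200})$. Put $\rho_0:=\rho$ and $\rho_{i+1}:=\rho_i^{11/12}$. Let $I$ be the first index with $\rho_I\le D$. Then $I\le12\log\log\rho$.

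Set $\lambda_i:=400^{\,i-I}M/5$. For large $M$,

$$\lambda_0\ \ge\ \frac M{5(\log\rho)^{72}}\ \ge\ \sqrt M\ \ge\ \log(35M\rho^2).$$

We show by downward induction that $\Delta(\rho_i)\le e^{-\lambda_i}$. For $i=I$, this follows from (5.1). For $i<I$, Proposition 5.1 with $L=\lambda_{i+1}/5$ gives

$$\Delta(\rho_i)\le7M\rho^2\big(4e^{-\lambda_{i+1}/200}+e^{-\lambda_{i+1}/5}\big)\le35M\rho^2e^{-2\lambda_i}\le e^{-\lambda_i}.$$

Hence $\Delta(\rho)\le e^{-\sqrt M}$. Apply this to the indicators of the events determined by $F$. □

**6. Contours, exponents and noise.** To prove Theorem 1.1, we need a tame observable that records the shapes of the large contours.

Fix a polygon $Q$ with one of the two boundary conditions of the theorem, and fix a large integer $q$. In each of the three lattice directions, number the lattice lines consecutively, with line $0$ through the origin. Keep the lines numbered $\lfloor in/q\rfloor$, $i\in\mathbb Z$. They cover the boundary of $nQ$, and they cut the plane into cells of diameter $O(n/q)$.

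Let $\mathcal P$ be the set of their intersection points within distance $n$ of $nQ$. Call the segments between consecutive intersection points *gates*. For large $n$ and $z\in nQ\setminus\mathcal P$, the ball of radius $\operatorname{dist}(z,\mathcal P)/100$ around $z$ meets at most one gate.

Orient the contours with black on the left. The *word* of a contour is the sequence of gates that it meets, with consecutive repetitions deleted. For a loop, the word is cyclic. Let $F_q$ be the multiset of the words of all contours that meet at least two gates.

**Lemma 6.1.** *There is a constant $C'=C'(Q,q)$ such that $F_q$ is $(C'\log n,C'n)$-tame for large $n$.*

PROOF. Fix an interior site $z$ of $nQ$ and put $t:=\lfloor\operatorname{dist}(z,\mathcal P)/100\rfloor$. We may assume that $t\ge8$. If there is a contour between the two boundary points, regard it as closed up outside $nQ$.

Delete the six dual edges around $z$. The contours that met this hexagon leave at most three *arcs*, each running from the hexagon back to it. The arcs do not depend on the colour of $z$, which only decides how they are joined. Suppose that this colour affects $F_q$. Then some arc leaves $B(z,t)$, since otherwise none of the affected contours is recorded. Choose such an arc and call it *long*.

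First suppose that $B(z,t)$ does not meet the boundary of $nQ$. Let $d\in\{1,2,4,\dots\}$ be minimal such that the other arcs lie in $B(z,2d)$. If $d\ge2$, then two arcs leave $B(z,\min\{d,t\})$, so there are four alternating arms up to that radius. If $t<8d$, we already have a pinch of radius $t$.

If $t\ge8d$, the only recorded contour affected is the one containing the long arc, and its two versions differ only inside $B(z,2d)$. For their words to differ, exactly one version must cross a gate $G$ on its way between the two ends of the long arc. Moreover, neither end of the long arc can cross $G$ before it leaves $B(z,t)$, because repetitions are deleted. So both ends cross $A(z;4d,t)$ on the same side $H$ of $G$. This gives three alternating arms in $H$, and hence a pinch. There are $O(\log n)$ possibilities for $d$ and $H$.

Now suppose that the boundary of $nQ$ is at distance $u\le t$ from $z$. No contour meets the gate in $B(z,t)$, so $F_q$ can change only if two arcs leave this ball. Put $d:=\max\{1,u-1\}$, and let $H$ be the half-plane that agrees with $nQ$ in the ball. The four ends of the two arcs give four alternating arms in $A(z;1,d)$ if $d\ge2$. Between them, they give three alternating arms in $A(z;4d,t)\cap H$. None of these arms uses a recoloured boundary site, so again a pinch occurs. □

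PROOF OF THEOREM 1.1. Take $C=6100$ and $M:=\lceil(\log n)^{201}\rceil$. For large $n$, Theorem 1.2 applies to every $(O(\log n),O(n))$-tame observable, with an error smaller than any power of $1/n$.

(i) The statement about quads follows from Lemma 3.3. By Lemma 6.1, we can couple $\sigma_n$ and $\omega$ so that $F_q(\sigma_n)=F_q(\omega)$ with probability tending to $1$. After a contour meets a gate, it stays in the two adjacent cells until it meets a different gate. Hence contours with the same word are within distance $O(n/q)$ of each other, and the unrecorded contours have diameter $O(n/q)$. The rescaled contours of $\omega$ converge to $CLE_6$ or to $SLE_6$, according to the boundary condition [4, 5, 19]. Now let $n\to\infty$, and then $q\to\infty$.

(ii) Whether the cluster of $z$ reaches distance $r$ is determined by the colour of $z$ and the reading of $A(z;1,r)$. For $\omega$, this event has probability $r^{-5/48+o(1)}$ [12]. This gives the first statement.

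Consider next the event that two given neighbours have opposite colours and that both of their clusters reach distance $r$. It is also tame, and for $\omega$ it has probability $r^{-1/4+o(1)}$ [20]. Two such events, with $r$ comparable to $n$, sandwich the event that the dual edge between the neighbours lies on a contour of diameter at least $n$. Sum over the dual edges in $B(0,n)$.

(iii) Condition on the old signs and on the set of resampled lines. The new colouring is then a line model built on the resampled lines, with the remaining signs absorbed into $\tau$. By the Chernoff bound, with probability tending to $1$, every site of $nQ$ lies on at least $\varepsilon(\log n)^C/2\ge M^{30}$ resampled lines. We may add private lines at the sites outside $nQ$. By Theorem 1.2, the conditional probability of the new crossing is within $o(1)$ of the crossing probability for $\omega$. □

**7. A model with exactly linear entropy.** The construction combines two ideas from derandomization. A planar block influences connectivity only through its boundary, as in [10]. And by Carathéodory's theorem, any law on a finite set can be replaced by one that lives on $r+1$ points of its support and has the same $r$ prescribed expectations, as in [11].

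PROOF OF THEOREM 1.3. A *test of scale $N$* is an event saying that certain quads are all crossed, where there are at most $N^{1/4}$ quads, they are drawn on a common translate of $N\mathbb T$, and they lie in a ball of radius $N^{5/4}$. Such a ball contains $O(N^{1/2})$ points of the coarse lattice. Hence at most $\exp(CN^{3/4})$ tests of scale $N$ involve any given site.

For $R=1,2,4,\dots$, tile $\mathbb T$ in a nested way by rhombi of $R\times R$ sites, called *$R$-blocks*. Put $p_R:=2^{12}R^2$. We construct laws $\mu_R$ with the following properties:

- the $R$-blocks are independent, and $\mu_R$ is invariant under translations by $p_R\mathbb T$;
- each $R$-block takes at most $C^R$ values, all of which are possible under $\mu_{R/2}$;
- every test has the same probability as for $\omega$.

Let $\mu_1$ be the law of $\omega$. Given $\mu_{R/2}$, go through the classes of $R$-blocks modulo $p_R\mathbb T$, one at a time. Let $b$ be a block of the current class.

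Any choice of at most three lattice lines cuts $b$ into at most seven convex pieces. The corresponding *wiring* of $b$ consists of the colours on these lines and on the boundary of $b$, together with the black connections between those sites within each closed piece. By planarity, the connections in each piece form a noncrossing partition. So a wiring takes at most $C^R$ values, and there are $O(R^3)$ choices of lines.

We look for a new law of $b$, within its present support, that preserves

(a) the law of each of these wirings, and

(b) the probability of each test of scale $N\le10R$ that involves $b$, when all other blocks keep their present laws.

These are at most $C^R$ linear conditions. By Carathéodory's theorem, there is such a law with at most $C^R+1$ values. Give it to every block in the class of $b$.

A test with $N\le10R$ involves at most one block of this class, so its probability is unchanged, by (b) and periodicity. For a test with $N>10R$, each block meets at most three lines of the coarse lattice. The test then depends on the block only through one of its wirings, so its probability is unchanged by (a). When all classes have been treated, we have $\mu_R$.

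Average $\mu_R$ over translations, and let $\mu$ be a subsequential weak limit as $R\to\infty$. Then $\mu$ is translation invariant, and it gives every test exactly its Bernoulli probability.

Given $n$, take the least $R\ge2n+1$. Under all the later laws, the $R$-blocks take at most $(p_R/R)^2C^R$ values in total. Every translate of $B(0,n)$ lies in a $2\times2$ array of $R$-blocks, in one of $R^2$ positions. So, after enlarging $C$, the restriction to $B(0,n)$ takes at most $C^n$ values under $\mu$.

It remains to get ergodicity. Fix quads $Q_1,\dots,Q_m$, and let $E_N$ be the event that all the $NQ_i$ are crossed. Let $X_N$ be the average of the indicators of $\lfloor cN^{1/4}\rfloor$ translates of $E_N$ by vectors of $N\mathbb T$. For a small $c>0$, we can choose these to depend on disjoint sets of sites in one ball of radius $N^{5/4}$. For large $N$, the intersection of any ten or fewer of them is a test. Thus the tenth central moment of $X_N$ is the same as for independent events:

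$$\mathbb E_\mu\big(X_N-\mathbb P(\omega\in E_N)\big)^{10}=O(N^{-5/4}).$$

Let $\mathcal I$ be the invariant $\sigma$-field. Then $\mathbb E_\mu(X_N\mid\mathcal I)=\mu(E_N\mid\mathcal I)$. By Jensen's inequality and the Borel–Cantelli lemma,

$$\mu(E_N\mid\mathcal I)-\mathbb P(\omega\in E_N)\to0\qquad\text{almost surely.}$$

There are countably many finite families of quads, and joint laws follow by inclusion–exclusion. So almost every ergodic component of $\mu$ has the required properties. □

**8. Concluding remarks and open problems.**

*Bounded $k$.* We have made no effort to reduce the exponent $6100$. However, our method adds up one error for each site, so each error has to be $o(n^{-2})$. For fixed $k$, the relation (1.1) is present at a bounded scale around every site, and one would have to show that its effects cancel. Without threefold rotational symmetry, we see no reason for them to cancel completely. For the $4$-xor model of [17], it may therefore be necessary to allow a linear change of coordinates in the conjecture.

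*Is limited independence enough?* With the shortest directions, (1.1) shows that the models of Theorem 1.1 can fail to be more than $(\log n)^{O(1)}$-wise independent. Benjamini, Gurel-Gurevich and Peled [2] studied how little such independence says about percolation. In fact, even $n^{3/8-\varepsilon}$-wise independence does not determine crossing probabilities.

To see this, let $f$ be the crossing indicator of an $n\times n$ rhombus, so that $\mathbb Ef(\omega)=1/2$. Suppose that every $K$-wise independent fair colouring has crossing probability at most $7/10$. By linear programming duality, there is a polynomial $p\ge f$ of degree at most $K$ with $\|p-f\|_1\le1/5$.

The noise operator $U_r$ is a contraction of $L^1$ for $r\in[-1,1]$, and $U_rp$ is a polynomial of degree at most $K$ in $r$. Markov's inequality for polynomials, used as in [6], gives $\|U_rp-p\|_1\le K^2(1-r)$. Hence

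$$\|U_rf-f\|_1\le2/5+K^2(1-r).$$

For $1-r=n^{-3/4+\varepsilon}$, the variance of $U_rf$ tends to $0$ by [7], so the left-hand side tends to $1/2$. This is impossible for $K\le n^{3/8-\varepsilon}$. What is the least exponent $\beta$ for which $n^{\beta+\varepsilon}$-wise independence forces Cardy's formula?

*Other lattices.* Sections 4 and 5 use the value of the four-arm exponent only through the fact that it exceeds $1$. We therefore expect Theorem 1.2 to extend to the bond versions of $k$-xor on $\mathbb Z^2$, but we have not written out the changes to Section 3.

*How small can the entropy be?* The linear bound in Theorem 1.3 comes from preserving the whole wiring of a block, although a large cluster uses very little of it. Is there a stationary colouring with the scaling limit of critical percolation and entropy $n^{o(1)}$ in $B(0,n)$?
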